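# The Approximation Complexity of Partition Functions is Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the complexity of approximating a partition function cannot be determined from the functions that define it, even on the Boolean domain. From any Turing machine we compute a single strictly positive, rational-valued pseudo-Boolean function $f$. If the machine runs forever, the counting Constraint Satisfaction Problem (CSP) defined by $f$ has a deterministic fully polynomial approximation scheme. If it halts, approximation is NP-hard. We also compute a graph $H$ for which approximately counting $H$-colourings is equivalent to #BIS in the first case and to #SAT in the second.

## 1 Introduction

A classification theorem for counting problems usually comes with a test that says which class a given problem belongs to. For exact counting, such tests are known in great generality. Dyer and Richerby [12] showed that Bulatov's dichotomy for counting CSPs [4] is decidable, and Liu and Meng [22] recently proved decidability for complex algebraic weights.

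For approximate counting, only special cases have been classified. Dyer, Goldberg and Jerrum [11] proved a trichotomy for unweighted Boolean constraints. Weighted constraints have been treated when all unary weights are available [5, 7] and, on the Boolean domain, when one increasing and one decreasing unary weight are available [1]. Functional clones were introduced in [5] as a tool for this programme. Bulatov, Goldberg, Jerrum, Richerby and Živný [6] studied the Boolean functional clones with no assumption on unary weights, and found that there are far too many to list. This leaves open the question that motivates the subject: is there a usable criterion that separates the finite languages that can be approximated from those that cannot?

We show that there is none, unless NP = RP. This is so even for a language consisting of one strictly positive function on the Boolean domain, and even under the promise that the problem is either deterministically approximable or NP-hard to approximate.

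The same method applies to approximately counting $H$-colourings, whose classification has been studied since the work of Dyer, Goldberg, Greenhill and Jerrum [10] and Kelk [20]. Galanis, Goldberg and Jerrum showed that the problem is #BIS-hard whenever $H$ has no trivial component [13], and they classified the version with lists [14]. Without lists, we show that no algorithm separates the #BIS-equivalent graphs from the #SAT-equivalent ones, unless the two classes coincide.

The source of undecidability is the theorem on subgroup tests with which Bowen, Chapman, Lubotzky and Vidick refuted the Aldous–Lyons conjecture [2, 3], building on MIP\* = RE [19]. We use it to construct two competing phases. The first is always easy. The second can outweigh the first on some instance exactly when the machine halts. The main difficulty is that an algorithm must handle every instance. On the Boolean domain, an instance can identify any argument of any constraint with any other, so it need not respect an encoding of larger objects by bits. In Section 5 we use a linear code to show that nothing is gained by disrespecting our encoding.

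Several ingredients have precedents. The expansion in Section 4 is a loop series, as in [8]. The algorithm in Section 6 is a polymer algorithm, in the tradition of [17, 21]. In Section 7, the ideas of selecting colours by their degrees and of letting one component of $H$ dominate another come from Goldberg, Kelk and Paterson [15]. Undecidability is known for other questions about homomorphisms and spin systems, such as homomorphism density inequalities [16] and spectral gaps [9]. Those results do not concern approximation complexity.

Our functions have large arity and our graphs are disconnected. We do not settle the classification for small arities or for connected graphs.

### 1.1 Counting CSPs and $H$-colourings

Let $f\colon\{0,1\}^n\to\mathbb Q_{\ge0}$. An instance of $\#\mathrm{CSP}(f)$ consists of a set of Boolean variables and a list of constraints. Each constraint is an $n$-tuple of variables, with repetitions allowed. The weight of an assignment is the product of the values of $f$ on the constraints. The output is the *partition function*, which is the total weight of all assignments. As in [6], $f$ is *permissive* if all its values are positive.

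For a fixed graph $H$, the problem $\#H\text{-Col}$ asks for the number $\hom(G,H)$ of homomorphisms from an input graph $G$ to $H$. A connected graph is *trivial* if it is a complete graph with all loops or a complete bipartite graph with none.

### 1.2 Approximation

An FPRAS approximates the output within a factor $e^{\pm\varepsilon}$, with probability at least $3/4$, in time polynomial in the input size and $1/\varepsilon$. An FPTAS does so deterministically. We use approximation-preserving (AP) reductions as defined in [10]. The problem #BIS is that of counting independent sets in bipartite graphs, and #SAT is that of counting satisfying assignments of CNF formulas.

Every problem in #P is AP-reducible to #SAT, and #SAT can be approximated with an NP oracle [10, 23]. Hence any of our problems that is NP-hard to approximate within a factor of 2 is #SAT-equivalent.

## 2 Notation and the models that we study

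We write $[d]=\{1,\dots,d\}$, and $|G|$ for the number of vertices of a graph $G$. Turing machines are run on the empty input. Both constructions pass through the following intermediate model.

**Definition 1.** Let $X$ be a finite set of *points*. Give each point $2d$ *ports*, named $(s,+)$ and $(s,-)$ for $s\in[d]$. A *wiring* on $X$ is a perfect matching between all the positive ports and all the negative ports. Its pairs are called *wires*. A wiring is *proper* if every wire joins two ports with the same index $s$.

A wiring defines $d$ partial injections of $X$: the $s$-th sends $x$ to $y$ if port $(s,+)$ of $x$ is wired to port $(s,-)$ of $y$. We call a set with $d$ partial injections a *partial action*, and view it as a digraph whose arcs have indices in $[d]$. Proper wirings correspond to $d$-tuples of permutations of $X$.

**Definition 2.** A *vertex model* consists of an alphabet $\Sigma=\{0,1\}^b$ and a function $r\colon\Sigma^{2d}\to\mathbb Q_{>0}$. Given a wiring $\Omega$ on $X$, label its wires independently and uniformly from $\Sigma$, and let $\mathbf a_x\in\Sigma^{2d}$ be the labels at the ports of $x$. We define

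$$\operatorname{val}_r(\Omega)=\mathbb E\prod_{x\in X}r(\mathbf a_x).$$

We write $\omega=\max r/\min r$. Changing the label at one port changes the product in Definition 2 by a factor of at most $\omega$.

## 3 Main theorems

**Theorem 3.** *There is an algorithm that, given a Turing machine $M$, outputs a permissive rational-valued function $f_M$ on the Boolean domain with the following properties.*

1. *If $M$ does not halt, then $\#\mathrm{CSP}(f_M)$ has an FPTAS.*
2. *If $M$ halts, then $\#\mathrm{CSP}(f_M)$ is NP-hard to approximate within a factor of 2.*

Theorem 3 is proved in Section 6.

**Theorem 4.** *There is an algorithm that, given a Turing machine $M$, outputs a bipartite graph $H_M$ that has no trivial component and has the following properties.*

1. *If $M$ does not halt, then $\#H_M\text{-Col}$ is #BIS-equivalent.*
2. *If $M$ halts, then $\#H_M\text{-Col}$ is #SAT-equivalent.*

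Theorem 4 is proved in Section 7.

**Corollary 5.** *Unless NP = RP, the set of permissive rational-valued functions $f$ on the Boolean domain for which $\#\mathrm{CSP}(f)$ has an FPRAS is not recursively enumerable. Unless #SAT is AP-reducible to #BIS, the same is true of the set of graphs $H$ for which $\#H\text{-Col}$ is #BIS-equivalent.*

*Proof.* Under these assumptions, the theorems reduce the complement of the halting problem to the two sets. ∎

Thus even an infinite, effectively given list of decidable sufficient conditions cannot describe the approximable cases.

## 4 Vertex models

Let $K$ be a finite set of words in the free group on $d$ generators, and let $c\colon2^K\to\mathbb Q\cap[0,1]$. The *score* of an action of this group on a finite non-empty set $X$ is

$$\frac1{|X|}\sum_{x\in X}c(\{w\in K\mid w\text{ fixes }x\}).$$

The pair $(K,c)$ is a *subgroup test*, and the supremum of the scores is its *sofic value*. In [2], a test is presented as a distribution over finitely many challenges, and $c$ is the probability of passing a random challenge.

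**Theorem 6** ([2, 3])**.** *There is an algorithm that, given $M$, outputs a subgroup test and a rational $\lambda>0$ such that the sofic value is $1$ if $M$ halts, and at most $1-\lambda$ otherwise.*

We convert the score into the logarithm of a partition function.

**Lemma 7.** *Given $M$ and a rational $\rho\in(0,1)$, one can compute a vertex model, with $d$ depending only on $M$, that has the following properties.*

1. *If $M$ does not halt, then every wiring $\Omega$ on every set $X$ has $\operatorname{val}_r(\Omega)\le\rho^{|X|}$.*
2. *If $M$ halts, then some proper wiring $\Omega$ on a non-empty set $X$ has $\operatorname{val}_r(\Omega)\ge\rho^{-|X|}$.*

*Proof.* Take the test from Theorem 6. We may assume that $\lambda\le1$ and that $K$ contains a generator.

A *pattern* is a partial action $F$ with a root, such that every word of $K$ can be followed from the root and these walks use all the points and arcs of $F$. Patterns are connected and have at least one arc. Up to isomorphism there are finitely many. Let $Q$ be their total number of points, and let $c_F$ be the value of $c$ on the set of words that return to the root of $F$.

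An *embedding* of $F$ in a partial action is an injection that preserves indexed arcs. For a wiring $\Omega$, let $P(\Omega)$ be the sum of $c_F$ over all embeddings of all patterns $F$ in its partial action. If every word of $K$ can be followed from $x$, then exactly one of these embeddings has its root at $x$. Otherwise none does. So for a proper wiring, $P(\Omega)/|X|$ is the score. For any wiring, it is at most the score of an action obtained by extending the partial injections to permutations.

Let the labels have one bit for each arc of each pattern, and regard the bits as signs $\pm1$. For a point $v$ of a pattern, define a monomial $m_v$ as follows. For each arc of index $s$ leaving $v$, include that arc's bit at port $(s,+)$. For each arc of index $s$ entering $v$, include that arc's bit at port $(s,-)$.

Choose a rational $0<\varepsilon<1/Q$ and put $\eta=\varepsilon^Q$. Let $\varepsilon_v=c_F\varepsilon^{Q-|F|+1}$ if $v$ is the root of $F$, and $\varepsilon_v=\varepsilon$ otherwise. Then $\prod_{v\in F}\varepsilon_v=\eta c_F$, and the function

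$$r_0=1+\sum_v\varepsilon_vm_v$$

is positive.

Expand the product that defines $\operatorname{val}_{r_0}(\Omega)$. Its terms correspond to partial maps $\psi$ from $X$ to the points of the patterns. A term has non-zero expectation exactly when, on each wire, the two ends use the same bit or neither uses a bit. Equivalently, whenever $\psi(x)$ is defined, every arc at $\psi(x)$ lifts to an arc at $x$ with the same index and direction, whose other end is mapped to the other end of the original arc.

Call a minimal non-empty map with this property a *cover*. The surviving terms are the unions of covers with disjoint domains. A cover maps onto a single pattern $F$, and all its fibres have the same size $q$. Its weight is therefore $(\eta c_F)^q$, and it has $q=1$ exactly when it is the inverse of an embedding. A cover is determined by any one pair $(x,\psi(x))$, so each point lies in at most $Q$ covers.

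Dropping the disjointness condition gives

$$\ln\operatorname{val}_{r_0}(\Omega)\le\eta P(\Omega)+Q\eta^2|X|.$$

For a lower bound, keep only the embeddings, and admit them one at a time. Each meets at most $Q^2$ others, so admitting an embedding of $F$ multiplies the sum by at least $1+\eta c_F(1+\eta)^{-Q^2}$. Together, these bounds give

$$|\ln\operatorname{val}_{r_0}(\Omega)-\eta P(\Omega)|\le(Q^2+1)\eta^2|X|.$$

Choose $\varepsilon$ so that $(Q^2+1)\eta\le\lambda/8$, and let $r_1=(1-\eta(1-\lambda/2))r_0$. The logarithm of this scalar is within $\eta\lambda/8$ of $-\eta(1-\lambda/2)$. If $M$ does not halt, then $\ln\operatorname{val}_{r_1}(\Omega)\le-\eta\lambda|X|/8$ for every wiring. If $M$ halts, an action of score at least $1-\lambda/8$ gives $\ln\operatorname{val}_{r_1}(\Omega)\ge\eta\lambda|X|/8$.

Finally, let $r$ be the product of sufficiently many copies of $r_1$, acting on disjoint sets of label bits. This raises every value to the corresponding power. ∎

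## 5 Cables

In this section, we replace each port by a bundle of Boolean arguments. Fix the vertex model given by Lemma 7 with $\rho=1/4$.

### 5.1 A linear code

Let $h$ be a multiple of 20, and put

$$k=h^3,\qquad t=4h,\qquad j=h/20.$$

Given vectors $v_1,\dots,v_k\in\mathbb F_2^h$, the *codeword* of a *message* $x\in\mathbb F_2^h$ is $(v_p\cdot x)_{p\in[k]}$.

**Lemma 8.** *For all sufficiently large $h$, the vectors can be chosen so that the following hold.*

1. *For any $2t$ distinct indices $p_1,\dots,p_t,q_1,\dots,q_t$, at most $2^j$ pairs $(x,x')$ satisfy $v_{p_i}\cdot x=v_{q_i}\cdot x'$ for all $i$.*
2. *The codeword of every non-zero message has at least $k/10$ ones in each of its two halves.*

*Proof.* Choose the vectors independently and uniformly. For fixed indices, the $t$ vectors $(v_{p_i},v_{q_i})$ are independent and uniform in $\mathbb F_2^{2h}$. They are all orthogonal to a given $j$-dimensional subspace with probability $2^{-jt}$. So the first property fails with probability at most

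$$k^{2t}\,2^{2hj}\,2^{-jt}=h^{24h}\,2^{-h^2/10}=o(1).$$

By Chernoff's bound, the second fails with probability at most $2^{h+1}e^{-\Omega(k)}=o(1)$. ∎

Taking $x'=0$ in the first property shows that prescribing $t$ coordinates of a codeword leaves at most $2^j$ messages. Taking $x'=x$ shows the same for requiring equality in $t$ disjoint pairs of coordinates.

By exhaustive search, fix such a code with $h>\max(b,800)$, $2^{h/10}\ge\omega$ and $2^h\ge2\max r$.

### 5.2 The two phases

We define two functions of $n=2dk$ Boolean arguments. The arguments are grouped into $2d$ *cables* of $k$ positions each, one cable for each port $(s,\pm)$. In a positive cable, the first $k/2$ positions are *soft* and the others are *hard*. In a negative cable, the first $k/2$ are hard and the others are soft.

**Definition 9.** The function $g$ is zero unless every cable holds a codeword. In that case its value is $2^{-dh}r(\mathbf a)$, where $\mathbf a$ lists the first $b$ bits of each of the $2d$ messages. The function $u$ is

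$$u(\mathbf x)=\prod_{p=1}^n\theta_p^{x_p},$$

where $\theta_p=1/2$ for soft positions and $\theta_p=1/(dk)$ for hard positions.

A *network* $N$ is a set of variables with a list of constraints, each an $n$-tuple whose entries are variables or the constant $0$. We write $Z_g(N)$ for its partition function when every constraint uses $g$, and similarly for other functions. Note that $Z_u(N)$ is a product over the variables. Each variable contributes $1+\prod\theta_p\in[1,2]$, where the product is over its occurrences.

**Lemma 10.** *If $M$ halts, then some network $N$ without constants has $Z_g(N)>Z_u(N)$.*

*Proof.* Take the wiring $\Omega$ from Lemma 7(2). Use one constraint for each point. For each wire, use $k$ variables, placed in the same order in the cables at its two ends. Then $Z_g(N)=\operatorname{val}_r(\Omega)\ge4^{|X|}$. Every variable has one soft and one hard occurrence, so

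$$Z_u(N)=\bigl(1+\tfrac1{2dk}\bigr)^{dk|X|}\le e^{|X|/2}.\qquad∎$$

### 5.3 Arbitrary networks

The next lemma is the heart of the construction. Two correctly joined cables share $h$ bits of entropy, which is $h/2$ bits each. We show that a cable used in any other way is worth at most $2h/5$ bits, relative to $Z_u$.

**Lemma 11.** *If $M$ does not halt, then every network $N$ with $m$ constraints has $Z_g(N)\le4^{-m}Z_u(N)$.*

*Proof.* A variable that does not occur contributes 2 to both sides, so assume that there are none. Call an assignment *valid* if all $2dm$ cables of $N$ hold codewords. Such an assignment is determined by its messages.

Choose a maximal collection of disjoint pairs of cables such that, in each pair, the cables have opposite signs and carry the same message in every valid assignment. Let $B$ be the number of unpaired cables. We will prove the following.

*Claim.* Every choice of messages for the pairs extends to at most $2^{2hB/5}Z_u(N)$ valid assignments.

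To see that this suffices, extend the pairs arbitrarily to a wiring $\Omega$ on the set of constraints. There are $dm-B/2$ pairs. Changing the labels on the unpaired cables changes the product of the values of $r$ by a factor of at most $\omega^B$. Hence

$$Z_g(N)\le2^{-dhm}\,2^{h(dm-B/2)}\,\omega^B\operatorname{val}_r(\Omega)\,2^{2hB/5}Z_u(N)
=(\omega2^{-h/10})^B\operatorname{val}_r(\Omega)Z_u(N).$$

The lemma then follows from Lemma 7(1).

To prove the claim, we first single out three kinds of unpaired cable.

- A cable is *degenerate* if $t$ of its positions hold the constant $0$, or if it has $t$ disjoint pairs of positions such that the two positions in each pair hold the same variable. It can carry at most $2^j$ messages.
- A cable is *twisted* if there are another cable and $2t$ distinct indices $p_i,q_i$ such that, for each $i$, position $p_i$ of the first cable holds the same variable as position $q_i$ of the other. By Lemma 8(1), it can carry at most $2^j$ messages.
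- Call a variable *loose* if it occurs at most twice in $N$, and only in soft positions. A cable is *exposed* if it contains at least $7h$ loose variables.

A loose variable contributes at least $5/4$ to $Z_u(N)$ and lies in at most two cables. Since $(5/4)^{7/2}>2$, the number $E$ of exposed cables satisfies

$$2^{hE}\le Z_u(N).\tag{1}$$

We call all other unpaired cables *ordinary*. A position of a cable is *simple* if it holds a variable that occurs only once in that cable. In a non-degenerate cable, fewer than $4t$ positions are not simple.

Now order the cables. The paired cables come first, then the degenerate unpaired cables, and then the rest in uniformly random order. A cable is *early* if fewer than $t$ of its variables occur in preceding cables. Given the preceding messages, a cable that is not early can carry at most $2^j$ messages.

We show that an ordinary cable $C$ is early with probability at most $1/3$. Suppose not. Call another cable *close* if it shares at least $t$ variables with $C$. No close cable is paired or degenerate, since then $C$ would never be early. There cannot be two close cables, since $C$ would have to precede both.

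Take a maximal matching in the incidence graph between the variables of $C$ and the other cables. It has fewer than $3t$ edges. Otherwise, for $C$ to be early, fewer than $t$ of $3t$ specified cables could precede it, and this has probability at most $t/(3t+1)$. By maximality, fewer than $3t+3t^2$ variables of $C$ occur in other cables that are not close.

Consider the $k/2$ soft positions of $C$. Discard those that are not simple, those that hold a loose variable, and those whose variable occurs in another cable that is not close. This discards at most $4t+7h+3t+3t^2\le4t^2$ positions. The variable in a remaining position is not loose, so it occurs outside $C$. Therefore the close cable $C'$ exists, and it contains all the other occurrences of these variables.

Since $C'$ is not degenerate, we can discard fewer than $4t$ further positions so that each remaining variable occurs exactly once in $C'$. That occurrence is hard, because the variable is not loose.

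Fewer than $3t$ of these variables have different indices in $C$ and $C'$. Indeed, each such pair of indices shares an index with at most two others. So $3t$ such pairs would include $t$ with all indices distinct, and $C$ would be twisted.

We conclude that, at all but $5t^2$ of the soft positions of $C$, the same position of $C'$ is hard and holds the same variable. Thus $C$ and $C'$ have opposite signs. Since $5t^2=80h^2<k/10$, Lemma 8(2) shows that they carry the same message in every valid assignment. Both are unpaired, which contradicts the maximality of the collection of pairs.

It follows that, in some order, at most $B/3$ ordinary cables are early. Choose the messages of the unpaired cables in this order. There are at most $2^h$ choices for each exposed cable and each early ordinary cable, and at most $2^j$ for each other cable. The total is at most $2^{hE+hB/3+jB}$. Since $1/3+1/20<2/5$, the claim follows from (1). ∎

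We now remove the zeros of $g$. Fix a rational $\tau$ with $0<\tau<\min(2^{-n-2},g(\mathbf 0)/2)$, and let $g'=g+\tau$. Note that $0<g'<1$. Given *fields* $y_v\in[0,1]$, let $Z_{g'}(N,\mathbf y)$ and $Z_u(N,\mathbf y)$ be the partition functions in which setting a variable $v$ to 1 contributes an extra factor $y_v$.

**Corollary 12.** *If $M$ does not halt, then $Z_{g'}(N,\mathbf y)\le2^{-m}Z_u(N,\mathbf y)$ for every network $N$ with $m$ constraints and all fields $\mathbf y$.*

*Proof.* Both sides are affine in each $y_v$, and $y_v=0$ amounts to replacing $v$ by the constant $0$. So it suffices to consider networks with all fields equal to 1. Deleting a set $T$ of constraints, while keeping the variables, multiplies $Z_u$ by at most $2^{n|T|}$. By Lemma 11,

$$Z_{g'}(N)=\sum_T\tau^{|T|}Z_g(N-T)\le(\tfrac14+2^n\tau)^mZ_u(N)\le2^{-m}Z_u(N).\qquad∎$$

## 6 The Boolean domain

In this section, we prove Theorem 3. We add one argument, the *switch*, that selects the phase:

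$$\varphi(0,\mathbf x)=u(\mathbf x),\qquad\varphi(1,\mathbf x)=g'(\mathbf x).$$

Let $\kappa=1/(4(n+1))$. Choose an integer $R\ge1/\kappa$ so large that, with $\Delta=(n+1)^2R$,

$$(e\Delta R)^{1/R}\le2^\kappa\qquad\text{and}\qquad\sum_{D\ge R}\Delta D\,2^{-\kappa D}\le1.\tag{2}$$

The function in Theorem 3 is

$$f_M(z,\mathbf x^1,\dots,\mathbf x^R)=\prod_{i=1}^R\varphi(z,\mathbf x^i).$$

It is permissive, rational-valued and computable from $M$.

### 6.1 The algorithm

**Lemma 13.** *If $M$ does not halt, then $\#\mathrm{CSP}(f_M)$ has an FPTAS.*

*Proof.* Regard the input as an instance of $\#\mathrm{CSP}(\varphi)$. Let $\deg(v)$ be the number of occurrences of the variable $v$, and let $\deg(S)=\sum_{v\in S}\deg(v)$. Call $v$ *heavy* if $\deg(v)\ge R$, and *light* otherwise. Every variable used as a switch is heavy, although it may also occur in other positions.

For a set $S$ of heavy variables, let $Z(S)$ be the total weight of the assignments in which the heavy variables with value 1 are exactly those in $S$. The quantity $Z(\emptyset)$ is a product over the light variables, so it is easy to compute. It remains to approximate $\sum_SW(S)$, where $W(S)=Z(S)/Z(\emptyset)$.

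**Part One: the weights decay.** Fix $S$. Let $a$ be the number of constraints whose switch is in $S$, and let $a'$ be the number of occurrences of variables of $S$ in the other constraints. Those other constraints use $u$. Together they contribute a constant factor of at most $2^{-a'}$ and a field $y_v\in[0,1]$ on each light variable.

Let $N$ be the network formed by the first $a$ constraints, with their switches omitted and the heavy variables outside $S$ replaced by $0$. Its variables are the light variables and the members of $S$. Give the latter field 1. Summing over their values, instead of fixing them to 1, only adds terms. So Corollary 12 gives

$$Z(S)\le2^{-a'}Z_{g'}(N,\mathbf y)\le2^{-a'-a}Z_u(N,\mathbf y)\le2^{-a'-a+|S|}Z(\emptyset).$$

The last step holds because each light variable contributes the same factor to $Z_u(N,\mathbf y)$ as to $Z(\emptyset)$. Now $\deg(S)\le(n+1)(a+a')$ and $|S|\le\kappa\deg(S)$, so

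$$W(S)\le2^{-3\kappa\deg(S)}.\tag{3}$$

**Part Two: the weights factorise.** Call two heavy variables *adjacent* if they occur in the same constraint, or in two constraints that share a light variable. A heavy variable $v$ has at most $\Delta\deg(v)$ neighbours. A *polymer* is a non-empty connected set of heavy variables.

A constraint that does not meet $S$ contributes the same unary weights to $Z(S)$ as to $Z(\emptyset)$. Constraints that meet different components of $S$ are distinct and share no light variable. Hence $W(S)$ is the product of $W(\gamma)$ over the components $\gamma$ of $S$. Each $W(\gamma)$ can be computed by summing over at most $n\deg(\gamma)$ light variables.

A breadth-first search of a polymer with $\deg(\gamma)=D$ inspects at most $\Delta D$ neighbours and accepts at most $D/R$ of them. So at most $(e\Delta R)^{D/R}\le2^{\kappa D}$ such polymers contain a given variable $v$. They can be listed in time $2^{O(D)}$ times a polynomial. By (2) and (3),

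$$\sum_{\gamma\ni v}W(\gamma)\,\Delta\deg(\gamma)\,2^{\kappa\deg(\gamma)}\le1.\tag{4}$$

**Part Three: a truncated recursion.** For a set $U$ of heavy variables and $v\in U$, let

$$\Xi(U)=\sum_{S\subseteq U}W(S),\qquad\ell(U,v)=\ln\frac{\Xi(U)}{\Xi(U-v)}\ge0.$$

Let $\gamma^+$ consist of $\gamma$ and its neighbours. Splitting on the component that contains $v$ gives

$$\ell(U,v)=\ln\Bigl(1+\sum_{v\in\gamma\subseteq U}W(\gamma)\,\frac{\Xi(U\setminus\gamma^+)}{\Xi(U-v)}\Bigr).$$

Deleting variables one at a time expresses the last ratio as $\exp(-\sum_i\ell(U_i,v_i))$, with at most $\Delta\deg(\gamma)$ terms in the sum.

Define $\ell_L(U,v)\ge0$ by the same recursion, keeping only polymers with $\deg(\gamma)\le L$ and using $\ell_{L-\deg(\gamma)}$ for the inner terms. We claim that $|\ell-\ell_L|\le2^{-\kappa L}$. The functions $\ln(1+x)$ and $e^{-x}$ are 1-Lipschitz on $[0,\infty)$. By induction, each polymer, whether kept or omitted, contributes an error of at most

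$$W(\gamma)\,\Delta\deg(\gamma)\,2^{-\kappa(L-\deg(\gamma))}.$$

The claim follows from (4).

The recursion makes $2^{O(D)}$ calls with parameter $L-D$, for each $1\le D\le L$. So the rational number $e^{\ell_L}$ can be computed in time $2^{O(L)}$ times a polynomial. Finally, $\ln\sum_SW(S)$ is a sum of at most $|V|$ terms $\ell(U,v)$, where $V$ is the set of variables. Taking $L=\lceil\kappa^{-1}\log_2(|V|/\varepsilon)\rceil$ gives an FPTAS. ∎

### 6.2 Hardness

**Lemma 14.** *If $M$ halts, then $\#\mathrm{CSP}(f_M)$ is NP-hard to approximate within a factor of 2.*

*Proof.* Take $R$ disjoint copies of the network $N$ from Lemma 10. Combine the $R$ copies of each constraint into one $f_M$-constraint, and give all of these the same switch. Summing out the other variables gives a unary function proportional to $[1,\alpha]$, where

$$\alpha=(Z_{g'}(N)/Z_u(N))^R>1.$$

Identifying all the arguments of $f_M$ gives the unary function $[1,g'(\mathbf 1)^R]$, which favours 0. With polynomially many copies of it, we can pin a variable to 0 with exponentially small error.

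Now pin all the arguments of $f_M$ to 0, apart from the switch and one soft position. Let $A$ be the resulting binary function. A word of weight one is not a codeword, so

$$A(0,0)=1,\quad A(0,1)=\tfrac12,\quad A(1,0)=g'(\mathbf 0)^R,\quad A(1,1)=\tau g'(\mathbf 0)^{R-1}.$$

Therefore $A(x,y)A(y,x)=\beta^{x+y}\chi^{xy}$, where $\beta=g'(\mathbf 0)^R/2<1$ and $\chi=(2\tau/g'(\mathbf 0))^2<1$.

Let $\Gamma$ be a graph with $q$ vertices and independence number $i$. Put $F=(32\alpha)^q$. Place enough copies of $A(x,y)A(y,x)$ on each edge that the resulting power of $\chi$ is at most $(\alpha F)^{-q}$. Then add copies of $[1,\alpha]$ at each vertex until its total unary weight, including the powers of $\beta$, lies in $[F,\alpha F]$. This instance has polynomial size.

Normalise so that the all-zero assignment has weight 1. An independent set $I$ has weight between $F^{|I|}$ and $(\alpha F)^{|I|}$, and any other set has weight at most 1. Make the total contribution from failed pins at most 1. The normalised partition function then lies between $F^i$ and $2(2\alpha)^qF^i$. An approximation within a factor of 2 determines $i$. ∎

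Lemmas 13 and 14 prove Theorem 3.

## 7 $H$-colourings

In this section, we prove Theorem 4. We use two results of Galanis, Goldberg and Jerrum.

**Theorem 15** ([13, 14])**.** *If $H$ has no trivial component, then #BIS is AP-reducible to $\#H\text{-Col}$. If $H$ is a connected bipartite permutation graph, then counting list $H$-colourings is AP-reducible to #BIS.*

A connected bipartite graph is a *bipartite permutation graph* if its two sides can be ordered so that the neighbourhoods of the vertices on one side are intervals with non-decreasing endpoints.

We allow the vertices of $H$, which we call *colours*, to have positive rational weights. To remove the weights, multiply them by a common denominator $D$ and replace each colour by the corresponding number of twins. This multiplies $\hom(G,H)$ by $D^{|G|}$ and preserves both hypotheses of Theorem 15.

### 7.1 Systems

We first construct the two phases on graphs whose vertices have prescribed types.

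**Definition 16.** A *system* is a bipartite graph whose two sides consist of *elements* and *blocks*. Each block has a type in $\{+,-,*,0,1,\dots,d\}$.

Let $\mathcal S$ be the following family of sets of types:

$$\{+,-\},\qquad\{+,-,*\},\qquad\{s,+\}\ \text{ and }\ \{s,-\}\quad(0\le s\le d).$$

For a system $G$ and $S\in\mathcal S$, let $G_S$ be the subgraph induced by all the elements and the blocks with types in $S$. Let $\delta_S$ be the number of vertices missed by a maximum matching of $G_S$, and let $\delta=\sum_S\delta_S$. If $G$ has $\nu$ elements, then each $G_S$ has at most $\nu+\delta$ blocks. So, with $c=|\mathcal S|+1$,

$$|G|\le c(\nu+\delta).\tag{5}$$

For a rational $\mu\ge1$, the easy phase is

$$Z_1(G)=\prod_{S\in\mathcal S}\ \sum_{I\text{ independent in }G_S}\mu^{2|I|-|G_S|}.$$

By König's theorem, the largest exponent in the factor for $S$ is $\delta_S$. Therefore

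$$\mu^\delta\le Z_1(G)\le2^{c|G|}\mu^\delta.\tag{6}$$

For the other phase, take the vertex model from Lemma 7 with $\rho=36^{-c^2}$. The *element colours* are the triples $(\sigma,\mathbf a,z)\in\{+,-\}\times\Sigma^{2d}\times[3]$. The *block colours* of each type, and their neighbours, are as follows.

| Type | Block colours | Adjacent element colours |
|---|---|---|
| $+$ or $-$ | one colour | those whose sign $\sigma$ is this type |
| $0$ | $(\mathbf a,z)$ | $(+,\mathbf a,z)$ and $(-,\mathbf a,z)$ |
| $s\in[d]$ | $\xi\in\Sigma$ | $(\sigma,\mathbf a,z)$ with $a_{s,\sigma}=\xi$ |
| $*$ | $z'\in[3]$ | $(+,\mathbf a,z)$ with $z=z'$, and $(-,\mathbf a,z)$ with $z\ne z'$ |

The colour $(+,\mathbf a,z)$ has weight $r(\mathbf a)|\Sigma|^{-d}$, and all other colours have weight 1. Let $Z_0(G)$ be the total weight of the colourings of $G$ that respect types and adjacency.

**Lemma 17.** *One can compute $\mu$ so that, if $M$ does not halt, every system $G$ has $Z_0(G)\le2^{-|G|}Z_1(G)$.*

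*Proof.* All implied constants in this proof are computable from the vertex model. Let $V^+$ and $V^-$ be the sets of elements adjacent to a block of type $+$ and of type $-$, respectively. We may assume that they are disjoint, since otherwise $Z_0(G)=0$. Fix a maximum matching of each $G_S$.

The matching of $G_{\{+,-\}}$ shows that at most $\delta$ elements lie outside $V^+\cup V^-$, and that $|V^\sigma|$ is within $\delta$ of the number of blocks of type $\sigma$. Comparing with $G_{\{+,-,*\}}$ shows that at most $2\delta$ blocks have type $*$.

In $G_{\{s,+\}}$, the blocks of type $+$ are matched to all but $2\delta$ elements of $V^+$. So, with $O(\delta)$ exceptions on each side, this matching pairs the blocks of type $s$ with the elements of $V^-$. Similarly, the matching of $G_{\{s,-\}}$ pairs them with the elements of $V^+$.

Call a block of type $0$ a *point* if it has both partners, and write $x^+$ and $x^-$ for the partners of a point $x$. There are $m=\nu/2-O(\delta)$ points. For $s\in[d]$, a block of type $s$ with partners $x^+$ and $y^-$ defines a wire from port $(s,+)$ of $x$ to port $(s,-)$ of $y$. This leaves $O(\delta)$ ports unused. Join them arbitrarily to obtain a wiring $\Omega$.

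A colouring of $G$ gives each point a value $z$ and a tuple $\mathbf a$ of port labels. The labels agree along every wire that comes from a block. These data determine the colours of all but $O(\delta)$ vertices. Making the labels agree along the added wires changes $O(\delta)$ labels. Hence, for a computable rational $C\ge1$,

$$Z_0(G)\le3^m\,2^{O(\delta)}\operatorname{val}_r(\Omega)\le3^\nu C^\delta\rho^{\nu/2}.$$

Take $\mu=6^cC$. By (5) and (6), $Z_0(G)/Z_1(G)\le3^\nu6^{-c(\nu+\delta)}\le2^{-|G|}$. ∎

We fix this value of $\mu$.

**Lemma 18.** *Suppose that $M$ halts. Given a graph $\Gamma$ with at least one edge, one can construct in polynomial time a system $G$ and a number $U\ge1$ with the following properties.*

1. *$Z_0(G)+Z_1(G)$ is at least $20U$ if $\Gamma$ is 3-colourable, and at most $U$ otherwise.*
2. *Every type occurs and every block has a neighbour. For each $S\in\mathcal S$, every element has a neighbour with type in $S$ and a neighbour with type outside $S$.*

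*Proof.* Take disjoint copies of the proper wiring from Lemma 7(2), with $m\ge|\Gamma|$ points in total. For each point $x$, create elements $x^+$ and $x^-$. Give each a private block whose type is its sign, and join the two by a block of type $0$. For each wire of index $s$ from $x$ to $y$, join $x^+$ and $y^-$ by a block of type $s$. Identify the vertices of $\Gamma$ with distinct points. For each of its $q$ edges $xy$, join $x^+$ and $y^-$ by a block of type $*$. The second property is immediate.

Here $\delta=q$, so (5) and (6) give $Z_1(G)\le U$, where $U=2^{c^2(2m+q)}\mu^q$. The blocks of type $*$ require the values $z$ to form a proper 3-colouring of $\Gamma$. So $Z_0(G)=0$ if there is none, and $Z_0(G)\ge\rho^{-m}=36^{c^2m}$ otherwise. This exceeds $20U$ for a suitable $m=O(|\Gamma|+q)$. ∎

### 7.2 The graph

We now remove the types by making them part of the colours. Number the types $1,\dots,p$, where $p=d+4$. Let $L=3p^3$, and let $B$ be a large integer.

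For $S\in\mathcal S$, construct a graph $J_S$ as follows. Start with a path on the vertices $-4,\dots,4$. For each type $i$, add a set $A_i$ of $B^{p^2-i^2}$ vertices. These are adjacent to $4$ if $i\in S$, and to $-4$ otherwise. At each of the two ends, add a sequence of further vertices, just long enough to join every vertex of each $A_i$ at that end to the first $B^{L+i}-1$ of them. Thus the vertices of $A_i$ have degree $B^{L+i}$. The graph $J_S$ is connected and bipartite. We call its sides *even* and *odd*, according to the path.

Form $E_S$ from $J_S$ by splitting each of the vertices $0$ and $1$ into an *occupied* copy of weight $\mu$ and a *vacant* copy of weight $1/\mu$, and deleting the edge between the occupied copies. Then $E_S$ is a bipartite permutation graph. To see this, order the middle parts of its sides as

$$-4,\,-2,\,0_{\rm occ},\,0_{\rm vac},\,2,\,4\qquad\text{and}\qquad-3,\,-1,\,1_{\rm vac},\,1_{\rm occ},\,3.$$

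Continue outwards at both ends, with the further vertices in sequence on the even side, and with the sets $A_i$ in increasing order of $i$ on the odd side.

Let $J$ be the product of the graphs $J_S$. Its vertices are the tuples whose coordinates are all even or all odd, and adjacency is coordinatewise. Let $H_1$ be the corresponding product of the graphs $E_S$, with weights multiplied.

For each type $i$, let $\mathbf b_i$ be the vertex of $J$ whose $S$-coordinate is $1$ if $i\in S$, and $-1$ otherwise. These vertices are distinct. Let the *leg* $\Lambda_i$ be the subgraph of $J$ induced by the tuples in which every coordinate is on the same side of $0$ as in $\mathbf b_i$, and at distance at least 2 from $0$. It contains $2\mathbf b_i$ and $4\mathbf b_i$.

Form $H_0$ from the element and block colours of Section 7.1 by adding a copy of each leg, with weights 1, and joining every block colour of type $i$ to $2\mathbf b_i$. Let $H_M$ be the disjoint union of $H_0$ and $H_1$. It is bipartite. Each of its components contains two vertices at distance 3, so no component is trivial.

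Both $H_0$ and $H_1$ project homomorphically to $J$. In $H_0$, the element colours project to $\mathbf 0$ and the block colours of type $i$ project to $\mathbf b_i$. For a homomorphism $\psi$ from a graph $G$ to $J$, let $w_0(\psi)$ and $w_1(\psi)$ be the total weights of its lifts to $H_0$ and $H_1$. If $G$ is connected, then

$$\hom(G,H_M)=\sum_\psi\bigl(w_0(\psi)+w_1(\psi)\bigr).\tag{7}$$

We have $w_0(\psi)=0$ unless $\psi$ uses only vertices and edges in the image of $H_0$. When it does, the vertices mapped to $\mathbf 0$ and to the $\mathbf b_i$ induce a system $G^\psi$, and

$$w_0(\psi)=Z_0(G^\psi),\qquad w_1(\psi)=Z_1(G^\psi).\tag{8}$$

The *$i$-th gadget* at a vertex consists of a new neighbour with $2i$ further leaves. Let $g_i(x)$ be the total weight of its colourings when the original vertex has colour $x$.

**Lemma 19.** *For sufficiently large $B$ and every $i$, the maximum of $g_i$ on $H_M$ is attained exactly at the two copies of $4\mathbf b_i$.*

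*Proof.* Implied constants are independent of $B$. First consider the gadget in $J_S$, where its value at $x$ is $\sum_{y\sim x}\deg(y)^{2i}$. Let $m_i=B^{2iL+p^2+i^2}$. A set $A_l$ adjacent to $x$ contributes $m_iB^{-(l-i)^2}$. Even vertices have degree $O(B^{p^2})$, so the value at an odd vertex is $O(B^{L+p+2ip^2})=O(m_i/B)$.

Thus the value is $\Theta(m_i)$ if $x$ is adjacent to $A_i$, and $O(m_i/B)$ otherwise. Among the vertices adjacent to $A_i$, the end of the path has strictly the largest value, because its neighbourhood strictly contains each of theirs.

In $J$, the value is the product of the values in the coordinates. The fibres of the projection from $H_M$ have total weight $O(1)$. So if some coordinate of the projection of $x$ is not adjacent to $A_i$, then $g_i(x)=O(m_i^{|\mathcal S|}/B)$. Otherwise the gadget stays within $\Lambda_i$, over which $H_0$ and $H_1$ both coincide with $J$. In that case $g_i(x)$ equals the value in $J$, which is uniquely maximised at $4\mathbf b_i$. ∎

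The conclusion of Lemma 19 can be checked for any given $B$, so a suitable $B$ is computable. This completes the construction.

### 7.3 Proof of Theorem 4

Suppose first that $M$ does not halt. By Theorem 15, $\#H_M\text{-Col}$ is #BIS-hard. For the reverse reduction, we may assume that the input $G$ is connected and bipartite.

Once we choose which side of $G$ is even, a homomorphism to $H_1$ is a tuple of independently chosen homomorphisms to the graphs $E_S$. By Theorem 15, a #BIS oracle lets us approximate $\hom(G,H_1)$. Since lists can be used to fix colours one vertex at a time, it also lets us sample $\psi$ with probability approximately proportional to $w_1(\psi)$, as in [18]. Under this distribution, (7) becomes

$$\hom(G,H_M)=\hom(G,H_1)\Bigl(1+\mathbb E\,\frac{w_0(\psi)}{w_1(\psi)}\Bigr).$$

By (8) and Lemma 17, the ratio is zero when $G^\psi$ is undefined, and at most $2^{-|G^\psi|}$ otherwise. We compute it by brute force if $|G^\psi|\le\log_2(10/\varepsilon)$, and replace it by zero otherwise. The ratio lies in $[0,1]$, so $O(\varepsilon^{-2})$ samples estimate its expectation to the required additive accuracy. This is an AP-reduction to #BIS.

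Now suppose that $M$ halts. Given $\Gamma$, take $G$ and $U$ from Lemma 18. For each type $i$, add a path $x_i,y_i,z_i$ and join $x_i$ to all the blocks of type $i$. Attach $N$ copies of the $i$-th gadget at $z_i$. The resulting graph $G'$ is connected. Consider

$$\hom(G',H_M)\Big/\prod_ig_i(4\mathbf b_i)^N.\tag{9}$$

By Lemma 19, the homomorphisms in which some $z_i$ does not project to $4\mathbf b_i$ contribute $2^{O(|G|)-\Omega(N)}$ to (9). This is at most 1 for a suitable $N=O(|G|)$.

In every other homomorphism, the projection on $G$ and the added paths is forced. Indeed, by Lemma 18(2), each coordinate of the image of an element is within distance 4 of both $4$ and $-4$, so the element projects to $\mathbf 0$. Each block of type $i$ lies on a path of length 4 from an element to $z_i$. So this block, $x_i$ and $y_i$ project to $\mathbf b_i$, $2\mathbf b_i$ and $3\mathbf b_i$. By (8), these homomorphisms contribute exactly $Z_0(G)+Z_1(G)$.

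Thus (9) is at least $20U$ if $\Gamma$ is 3-colourable, and at most $2U$ otherwise. So $\#H_M\text{-Col}$ is NP-hard to approximate within a factor of 2, and is therefore #SAT-equivalent. ∎
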